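# A 2.15-Approximation for Coloring Unit Disk Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ points in the plane, their unit disk graph joins every two points at distance at most $1$. Since 1991, a sweep is known to color such a graph with $3\omega-2$ colors, where $\omega$ is the clique number. Whether the factor $3$ can be lowered, as a bound on the chromatic number $\chi$ or as an approximation factor, has been a standing question. For fractional colorings, the factor is known to be at most $2.155$.

We show that $\chi\le2.149\,\omega+O(1)$, and we give a deterministic polynomial-time *$2.15$-approximation algorithm*. The bound also lowers the fractional factor to $2.149$. For the intersection graphs of the translates of any planar convex body, we improve $3\omega-2$ to $(7/3+o(1))\,\omega$.

The main tool is a *splitting theorem*. It divides the points into parts that share the cliques of thin stripes almost evenly, which a random division fails to do. Its proof groups nonadjacent pairs into dumbbells and shows that the pairs left over obey a packing bound.

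## 1 Introduction

Let $P$ be a set of $n$ points in the plane, where distinct points may have the same position. Let $\|\cdot\|$ be a norm with unit ball $U$. The graph $G$ has vertex set $P$ and an edge between $p$ and $q$ if $\|p-q\|\le1$. Two nonadjacent points are *far*. We write $\omega$, $\chi$, and $\chi_f$ for the clique number, the chromatic number, and the fractional chromatic number of $G$.

For the Euclidean norm, $G$ is a *unit disk graph*. For $U=K-K$, it is the intersection graph of the translates $K+p$ of a convex body $K$. Coloring unit disk graphs is a basic model of frequency assignment. The input consists of the points, and the goal is a proper coloring with as few colors as possible. Algorithms run in the real RAM model.

**Previous work.** A maximum clique of a unit disk graph can be found in polynomial time, but deciding $3$-colorability is NP-hard [CCJ90]. Peeters [Pee91] colors the points greedily in lexicographic order. The earlier neighbors of a point lie in a half-disk, which is a union of three cliques, so $3\omega-2$ colors suffice. The factor $3$ is also obtained in [MBH+95] and, by cutting the plane into stripes, in [GSW98]. The bound $3\omega-2$ extends to the translates of every planar convex body [KKN04]. To our knowledge, no smaller constant factor was known for unit disk graphs, with respect to either $\omega$ or $\chi$.

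There are unit disk graphs with $\chi/\omega$ arbitrarily close to $3/2$ [MPW98], and $\chi\le3\omega/2$ holds if no three points are pairwise far [Bru18]. Gerke and McDiarmid [GM01] average stripes over all shifts to prove $\chi_f\le(1+2/\sqrt3)\,\omega\le2.155\,\omega$, and they conjecture the factor $3/2$.

Their argument does not yield a coloring. To obtain one, we would have to give each point to a single shift, so that each of $m$ shifts receives cliques of size about $\omega/m$. Independent random choices fail. Consider $2k$ equally spaced points on a circle of diameter slightly more than $1$. Only antipodal points are far, so $\omega=k$, but a random $1/m$ fraction of the points has a clique of size about $2k/m$. Here, antipodal points must stay together.

**Our results.** Table 1 compares our bounds with the earlier ones.

1. **Unit disk graphs** (Theorem 11). We color every unit disk graph with at most $2.149\,\omega+O(1)$ colors in polynomial time. This gives a $2.15$-approximation for every value of $\omega$ (Corollary 12), as well as $\chi_f\le2.149\,\omega$ (Corollary 13).
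2. **Translates of a convex body** (Theorem 10). For every norm in the plane, $\chi\le(7/3+o(1))\,\omega$.
3. **Splitting** (Theorem 8). Given a locally bounded family of matchings of far pairs, we partition $P$ so that every part contains its share of every matching, possibly with the points paired differently.

| Graphs | Quantity | Bound | Reference |
|---|---|---|---|
| Unit disks | $\chi$ | $3\omega-2$ | [Pee91] |
| Unit disks | $\chi_f$ | $2.155\,\omega$ | [GM01] |
| Convex translates | $\chi$ | $3\omega-2$ | [KKN04] |
| Unit disks | $\chi$ | $2.149\,\omega+O(1)$ | Theorem 11 |
| Unit disks | approximation factor | $2.15$ | Corollary 12 |
| Unit disks | $\chi_f$ | $2.149\,\omega$ | Corollary 13 |
| Convex translates | $\chi$ | $(7/3+o(1))\,\omega$ | Theorem 10 |

*Table 1: Upper bounds for coloring.*

The plan of the proof resembles da Fonseca's work on minimum well-separated pair decompositions [Fon26]. There, compatible pairs of points are covered by a few dumbbells, and pairwise incompatible pairs satisfy a packing bound. We apply a similar dichotomy to the far pairs that certify the absence of large cliques. The points of a dumbbell may be dispersed, because they can be paired again. Pairs that do not group into dumbbells must stay together, and a packing bound makes this possible. Our notion of compatibility and our packing bound differ from those of [Fon26], and we prove what we need about them.

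Section 2 collects facts about stripes. Section 3 develops the dichotomy, and Section 4 derives the splitting theorem from it. Section 5 colors translates, and Section 6 colors unit disk graphs.

## 2 Stripes

This section expresses the clique bound of a stripe in terms of matchings. A *far matching* is a set of disjoint far pairs. A set $W$ that contains a far matching $M$ has no clique with more than $|W|-|M|$ points.

We use coordinates $(x,y)$ and a number $0<h<1$ such that $U$ contains $(\pm1,0)$, lies in the strip $|x|\le1$, and has a horizontal chord of length at least $1$ at height $h$. For the disk, any orthonormal coordinates and $h=\sqrt3/2$ will do. Other norms are treated in Section 5. A *stripe* is a set of the form $\{c\le y<c+h\}$. Distances, diameters, and inner products are Euclidean in these coordinates.

The next lemma is known for disks [GSW98]. We include a proof for all norms.

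**Lemma 1.** *In a stripe, the far pairs are the comparable pairs of a partial order $\prec$, and $p\prec q\prec r$ implies $x_r-x_p>1$. Hence every subset of a stripe can be colored with as many colors as its clique number, in polynomial time.*

*Proof.* For $|y|\le h$, let $f(y)=\max\{x:(x,y)\in U\}$. This function is concave, has its maximum $1$ at $0$, and satisfies $f(h)+f(-h)\ge1$. In particular, $f\ge0$. Write $p\prec q$ if $x_q-x_p>f(y_q-y_p)$. Two points of the stripe are far if and only if one precedes the other.

Let $p\prec q\prec r$, and let $y_1=y_q-y_p$ and $y_2=y_r-y_q$. If $y_1$ and $y_2$ have opposite signs, then $f(y_1)+f(y_2)\ge f(h)+f(-h)\ge1$. Otherwise $|y_1|+|y_2|\le h$, and $f(y)\ge1-|y|/h$ gives the same bound. Hence $x_r-x_p>1$, and $p\prec r$.

Cliques are antichains and independent sets are chains, so the last statement is Dilworth's theorem [Dil50]. ∎

**Lemma 2 (Windows).** *Let $S$ be a stripe that meets $P$, and let $0<\varepsilon\le1$. We can compute subsets $W$ of $P\cap S$, called windows, each with a far matching $M$, such that:*

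1. *every window has diameter at most $2$ and satisfies $|W|\le2\omega$ and $|W|-|M|\le\omega$;*
2. *every unit square meets $O(1/\varepsilon)$ windows;*
3. *every clique in $S$ lies in some window, except for at most $\varepsilon\omega$ of its points.*

*Proof.* Sort $P\cap S$ by $x$. Call every $\lceil\varepsilon\omega\rceil$-th point an *anchor*, starting with the first. The window of an anchor $p$ consists of $p$ and the later points with $x\le x_p+1$.

By Lemma 1, the points in a portion of $S$ of width $1$ split into at most $\omega$ chains, each with at most two points. The chains with two points form $M$. This proves (1). It also shows that such a portion contains $O(1/\varepsilon)$ anchors, which proves (2).

The $x$-coordinates in a clique differ by at most $1$. For (3), take the first anchor that does not precede the first point of the clique. If there is none, the clique has at most $\varepsilon\omega$ points. ∎

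## 3 Dumbbells and Fans

This section decomposes a far matching into pairs that may be dispersed and pairs that can be kept together.

For a far pair $\{a,b\}$, fix a unit outer normal $u$ of the ball $\|a-b\|\,U$ at the point $a-b$. We order the pair as $(a,b)$ so that the angle $\theta$ of $u$ lies in $[0,\pi)$. We call $a$ its *first point*, $b$ its *second point*, and $\theta$ its *angle*. By the choice of $u$,

$$\langle z,u\rangle\ge\langle a-b,u\rangle\quad\text{implies}\quad\|z\|>1.\tag{1}$$

A *dumbbell* $\{X,Y\}$ consists of two disjoint sets such that every point of $X$ is far from every point of $Y$. Two disjoint far pairs $(a,b)$ and $(a',b')$ are *compatible* if $a'$ is far from $b$ or $a$ is far from $b'$. A *ladder* of length $\ell$ is a sequence of disjoint far pairs $(a_1,b_1),\dots,(a_\ell,b_\ell)$ in which $a_j$ is far from $b_i$ whenever $i\le j$. If we cut a ladder into consecutive runs, the first points of a run and the second points of the previous run form a dumbbell.

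**Fans.** Let $e=(a,b)$ and $e'=(a',b')$ have normals $u,u'$ and angles $\theta,\theta'$. Write $e<e'$ if $\theta<\theta'$ and both vectors $z\in\{a'-a,\ b-b'\}$ satisfy

$$\langle z,u\rangle<0<\langle z,u'\rangle.\tag{2}$$

For $0\le\theta<\theta'<\pi$, condition (2) says that $z$ is a positive multiple of $(-\sin\psi,\cos\psi)$ for some $\psi\in(\theta,\theta')$. The sum of such a vector for $(\theta,\theta')$ and one for $(\theta',\theta'')$ is such a vector for $(\theta,\theta'')$. Hence $<$ is a partial order. A *fan* is a far matching that is a chain of this order.

**Lemma 3.** *For every integer $L\ge1$, a far matching can be partitioned into ladders of length $L$ and fewer than $2^L$ fans.*

*Proof.* We first show that two incomparable pairs are compatible. Let $\theta\le\theta'$. One of the four inequalities in (2) fails; if $\theta=\theta'$, this is automatic. If $\langle a'-a,u\rangle\ge0$ or $\langle b-b',u'\rangle\le0$, then $a'$ is far from $b$ by (1). If $\langle a'-a,u'\rangle\le0$ or $\langle b-b',u\rangle\ge0$, then $a$ is far from $b'$.

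On an antichain, we can therefore define a tournament in which an arc from $e$ to $e'$ implies that $a'$ is far from $b$. A tournament on $2^L$ vertices contains a transitive one on $L$ vertices, and this is a ladder. Remove ladders as long as an antichain of size $2^L$ exists. By Dilworth's theorem, the remaining pairs form fewer than $2^L$ chains. ∎

Different fans may share points. The following packing bound shows that a shared point rarely has very different angles in the two fans.

**Lemma 4 (Packing).** *Let $F$ and $F'$ be fans, and let $\varphi$ be an angle. At most $4$ points belong both to a pair of $F$ with angle less than $\varphi$ and to a pair of $F'$ with angle at least $\varphi$.*

*Proof.* Among five such points, two points $p$ and $p'$ have the same role, first or second, in $F$, and also the same role in $F'$. By (2) for $F$, the vector $p-p'$ is a nonzero multiple of $(-\sin\psi,\cos\psi)$ with $0<\psi<\varphi$. By (2) for $F'$, the same holds with $\varphi<\psi<\pi$. A nonzero vector determines $\psi$ modulo $\pi$, a contradiction. ∎

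A partition of the points into *blocks* is said to *separate* a pair if its two points lie in different blocks. A pair that occurs in several matchings is counted once for each.

**Lemma 5.** *Let $0<\varepsilon\le1$. Given at most $k$ fans with $\nu$ pairs in total, there is a partition into blocks of at most $10k^2/\varepsilon$ points that separates at most $\varepsilon\nu$ of these pairs.*

*Proof.* Sweep the pairs by increasing angle and collect them into groups, keeping equal angles together. Close a group as soon as it has at least $4k^2/\varepsilon$ pairs. The angles in a fan are distinct, so a group has at most $4k^2/\varepsilon+k$ pairs. At most $\varepsilon\nu/(4k^2)$ groups are closed.

Assign each point to the first group in which it occurs. The points assigned to a group form a block, and the points in no pair are singletons. A separated pair has a point that also occurs in an earlier group. We apply Lemma 4 at the first angle of each group, to each of the at most $k^2$ ordered pairs of fans. It shows that each group contains at most $4k^2$ separated pairs, and the first group contains none. ∎

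Lemmas 3 and 5 give blocks that are much larger than the ladders. We need the opposite, and we obtain it by looking for a gap among many scales, as in the strong regularity lemma [AFKS00].

**Lemma 6.** *For all integers $q,K\ge1$ and all $0<\varepsilon\le1$, there is a number $B^*$ with the following property. Given at most $q$ far matchings with $\nu$ pairs in total, we can find a number $B\le B^*$, a partition into blocks of at most $B$ points, and, in each matching, disjoint ladders of length at least $KB$, such that at most $2\varepsilon\nu$ pairs outside these ladders are separated.*

*Proof.* Let $\beta(L)=\lceil10(q2^L)^2/\varepsilon\rceil$ and $J=\lceil1/\varepsilon\rceil$. Define $L_J=1$ and $L_{i-1}=K\beta(L_i)$, and let $B^*=\beta(L_1)$.

In round $i=0,\dots,J$, apply Lemma 3 with length $L_i$ to what remains of each matching, and remove the ladders. Some round $i\ge1$ removes at most $\varepsilon\nu$ pairs. The pairs that remain after this round form at most $q2^{L_i}$ fans. By Lemma 5, a partition into blocks of at most $B=\beta(L_i)$ points separates at most $\varepsilon\nu$ of them. We keep the ladders of the rounds before $i$, whose length is at least $L_{i-1}=KB$. ∎

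## 4 Splitting

This section distributes blocks evenly among parts. We use the Beck–Fiala theorem [BF81]: if every column of a real matrix $A$ has $\ell_1$-norm at most $\Delta$, then a vector $\sigma$ of signs with $\|A\sigma\|_\infty\le2\Delta$ can be found in polynomial time.

**Lemma 7 (Balancing).** *Consider a partition into blocks and a family of nonempty sets, where each point lies in at most $\Delta$ sets. Let $b(X)$ be the size of the largest block that meets a set $X$. If $m$ is a power of two, the blocks can be distributed among $m$ classes so that every class contains $|X|/m\pm2\Delta\,b(X)$ points of every set $X$.*

*Proof.* Form a matrix with a row for each set $X$, a column for each block $Z$, and entries $|X\cap Z|/b(X)$. Each column has sum at most $\Delta$. The Beck–Fiala theorem divides the blocks into two classes, with error at most $\Delta\,b(X)$ on each set $X$. We recurse on both classes. Every level halves the earlier errors, so the total error is at most $2\Delta\,b(X)$. ∎

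A *demand* $(W,M)$ consists of a nonempty set $W\subseteq P$ of diameter at most $2$ and a far matching $M$ on $W$. A family of demands is *$q$-sparse* if every axis-parallel unit square meets at most $q$ of its sets $W$.

**Theorem 8 (Splitting).** *For every $q$, every $\varepsilon>0$, and every power of two $m$, there is a constant $C$ with the following property. Given a $q$-sparse family of demands whose sets have at most $N$ points, we can partition $P$ into $P_1,\dots,P_m$ in polynomial time so that, for every demand $(W,M)$ and every $i$:*

1. *$W\cap P_i$ has $|W|/m\pm C$ points;*
2. *$W\cap P_i$ contains a far matching with at least $|M|/m-\varepsilon N-C$ pairs.*

*Proof.* We prove (2) with $O(\varepsilon N)$ in place of $\varepsilon N$, for an absolute hidden constant. This suffices after rescaling $\varepsilon$.

Let $t\ge1/\varepsilon$ be a power of two, and let $K=5qt^2$. Let $q'=O(qt^2)$ bound the number of demands that meet a disk of radius $8t$. Let $B^*$ be given by Lemma 6 for $q'$, $K$, and $\varepsilon/q'$, and let $L=KB^*$. By Lemma 3, we partition every matching $M$ into ladders of length $L$ and fewer than $2^L$ fans. The pairs in these fans are the *fan pairs*.

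*Clusters.* We first partition $P$ into clusters of diameter at most $6t$ that separate few fan pairs of each demand. Cut the plane into square tiles of side $t$. For a tile $T$, let $T^+$ be the set of points within distance $2t$ of $T$. At most $q'$ demands meet $T^+$. Apply Lemma 5 to their fans, with error $\varepsilon/q'$. The resulting *$T$-blocks* have at most $B'$ points, for a constant $B'$, and they separate at most $\varepsilon N$ of these fan pairs.

A number $r\in\{1,\dots,t\}$ *cuts* a pair if exactly one of its points is within distance $2r$ of $T$. A pair of a demand is cut by at most one number. For each of the above matchings $M$ and each $r$, consider the first points of the fan pairs of $M$ that $r$ cuts. A point lies in at most $q$ of these sets. We apply Lemma 7 to them, with $t$ classes, and we give the number $r$ to the $T$-blocks of class $r$. Then at most $N/t+2qtB'$ fan pairs of each matching lie in one $T$-block and are cut by its number.

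The tile $T$ *claims* a point if the point is within distance $2r$ of $T$, where $r$ is the number of its $T$-block. Every point is claimed by its own tile. Fix an order of the tiles. Two points lie in the same *cluster* if the first tile $T$ that claims them is the same, and they lie in the same $T$-block.

Consider a demand $(W,M)$. Only $O(1)$ tiles have $T^+\cap W\ne\emptyset$. If the clusters separate a fan pair of $M$, then, for one of these tiles, either the $T$-blocks separate the pair or the number of its $T$-block cuts it. Hence the clusters separate $O(\varepsilon N+qtB')$ fan pairs of $M$.

*Blocks.* A cluster meets at most $q'$ demands. In each cluster, apply Lemma 6, with error $\varepsilon/q'$, to the fan pairs that lie inside it. This partitions the cluster into *final blocks* and creates additional ladders. The clusters that meet a set $W$ lie in a disk of radius $8t$, so together they contain at most $q'N$ fan pairs. Hence these applications leave at most $2\varepsilon N$ pairs of $M$ that are separated and in no ladder.

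In summary, all but $O(\varepsilon N+qtB')$ pairs of each matching $M$ lie in a ladder or inside a final block. Moreover, every ladder is at least $K$ times as long as the size of any final block that it meets. For the additional ladders, this follows from Lemma 6. For the original ones, it follows from $L=KB^*$.

*Parts.* Cut a ladder of length $\ell$ into $t$ consecutive runs of $\lfloor\ell/t\rfloor$ pairs, ignoring the remainder. Let $X_r$ and $Y_r$ be the first and the second points of run $r$. We apply Lemma 7 to the final blocks, with $m$ classes and the following sets for each demand $(W,M)$:

- the set $W$;
- the sets $X_r$ and $Y_r$ of every ladder of $M$;
- the set of first points of the pairs of $M$ that lie inside a final block and in no ladder.

A point lies in at most $2q$ sets. The classes are the parts $P_i$, and (1) follows.

For (2), a pair inside a final block goes entirely to one part. Thus each part receives a $1/m$ fraction of the pairs of the third kind, up to an error of $4qB^*$.

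Now consider a ladder of length $\ell$. The final blocks that it meets have at most $b=\ell/K$ points. Each $\{X_{r+1},Y_r\}$ is a dumbbell, and $P_i$ contains at least $\lfloor\ell/t\rfloor/m-4qb$ points of each of its two sets. We pair these points arbitrarily, as in linear grouping for bin packing [FL81]. The number of disjoint far pairs obtained in $P_i$ is at least

$$(t-1)\Bigl(\frac{\lfloor\ell/t\rfloor}{m}-4qb\Bigr)\ \ge\ \frac\ell m-\frac\ell t-5qtb\ =\ \frac\ell m-\frac{2\ell}t .$$

The ladders of $M$ are disjoint and have total length at most $N$. Summing over them gives (2).

*Running time.* We only consider tiles for which $T^+$ meets $P$. Every step consists of sorting, finding an antichain or a chain partition, examining a tournament of constant size, or applying the Beck–Fiala theorem. ∎

**Corollary 9.** *Suppose that $N=4\omega$ in Theorem 8, and that the demands include the windows of a stripe $S$, with the same $\varepsilon$. Then every clique of $P_i\cap S$ has at most $\omega/m+5\varepsilon\omega+2C$ points.*

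*Proof.* All but $\varepsilon\omega$ points of the clique lie in a window $W$. A clique of $W\cap P_i$ has at most $(|W|/m+C)-(|M|/m-4\varepsilon\omega-C)$ points, and $|W|-|M|\le\omega$. ∎

## 5 Coloring Translates

With the splitting theorem, the averaging of [GM01] produces an actual coloring. From now on, $o(\omega)$ refers to $\omega\to\infty$ with $m$ fixed, uniformly in $P$. The constants in $O(\cdot)$ do not depend on $m$, unless we write $O_m(\cdot)$.

**Theorem 10.** *For every $\delta>0$, there is a constant $C$ such that $\chi\le(7/3+\delta)\,\omega+C$ for every norm in the plane and every $P$.*

*Proof.* *Coordinates.* Let $g$ be the largest $y$-coordinate in $U$. We show that the coordinates of Section 2 can be chosen with $g\le4h/3$.

It is classical that $U$ has an inscribed affinely regular hexagon centered at the origin. By a linear map, we make it regular with side $1$, and we let $h=\sqrt3/2$. Choose supporting lines of $U$ at its vertices, parallel at opposite vertices. At each vertex, the angles between the line and the two incident sides sum to $\pi/3$.

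The part of $U$ beyond a side is bounded by the lines at the two ends of that side. The base angles of three consecutive sides sum to $\pi$. Hence some side has base angles with sum at most $\pi/3$, and $U$ extends at most $\frac12\tan(\pi/6)=h/3$ beyond it. Rotate this side to be horizontal. Then apply a horizontal shear that makes the supporting line at $(1,0)$ vertical. The shear preserves heights and horizontal lengths.

*Coloring.* Let $m$ be a large power of two, and let $\varepsilon=m^{-2}$. For each integer $j$, let $S_j$ be the stripe $jh/m\le y<jh/m+h$. The windows of all these stripes form an $O_m(1)$-sparse family. Split $P$ into $P_0,\dots,P_{m-1}$ by Theorem 8, and let $Q_j=P_{j\bmod m}\cap S_j$. The stripes with the same index modulo $m$ tile the plane, so the sets $Q_j$ partition $P$. By Corollary 9 and Lemma 1, each $Q_j$ can be colored with $(1+5/m)\,\omega/m+O_m(1)$ colors.

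Let $T=\lceil m(1+g/h)\rceil$. If $j'\ge j+T$, the $y$-coordinates of a point of $S_j$ and a point of $S_{j'}$ differ by more than $g$, so these points are far. Hence $T$ disjoint palettes suffice, where $Q_j$ uses palette $j\bmod T$. The total number of colors is $(1+g/h+O(1/m))\,\omega+O_m(1)$. ∎

For the disk, $g=1$, and this proof already gives $\chi\le(1+2/\sqrt3+o(1))\,\omega$.

## 6 Coloring Unit Disk Graphs

In this section, $U$ is the disk and $h=\sqrt3/2$. We go below $1+2/\sqrt3$ by placing the stripes that share a palette at distance $g=\cos\alpha$ instead of $1$, where $\alpha=\pi/18$. This creates a few conflicts. We spread them by averaging over directions and permuting colors, and we color the affected points by the sweep of [Pee91]. Uncoloring conflicting vertices and finishing greedily is a standard device in probabilistic coloring [MR02].

We use Haussler's packing lemma [Hau95]: in a set system of bounded VC-dimension on $N$ elements, a subfamily with pairwise symmetric differences larger than $\varepsilon N$ has $\varepsilon^{-O(1)}$ members.

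**Theorem 11.** *There is a constant $C$ such that every unit disk graph can be colored with at most $2.149\,\omega+C$ colors in polynomial time.*

*Proof.* We compute $\omega$ by [CCJ90]. Let $m$ be a large power of two, and let $\varepsilon=m^{-3}$. For $d=0,\dots,m-1$, let $(x_d,y_d)$ be the coordinates rotated by $2\pi d/m$. Let $S_{d,j}$ be the stripe $jh/m\le y_d<jh/m+h$.

*Test sets.* Let $N(p)$ be the set of points of $P$ within distance $1$ of $p$. Let $H(p)\subseteq N(p)$ consist of those that precede $p$ lexicographically, with ties broken in a fixed way. A sector of radius $1$ and angle $\pi/3$ has diameter $1$. Hence $N(p)$ is a union of six cliques, and $H(p)$ is a union of three.

Both families have bounded VC-dimension. For each cell of the unit grid, take the sets $N(p)$ with $p$ in the cell, and choose a maximal subfamily with pairwise symmetric differences larger than $\varepsilon\omega$. Do the same for the sets $H(p)$. We call the chosen sets *test disks* and *test half-disks*, respectively. Only $O(\omega)$ points lie within distance $1$ of a cell, so each cell contributes $O_m(1)$ test sets.

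By maximality, every $N(p)$ differs in at most $\varepsilon\omega$ points from a test disk $R(p)$ of its cell. Similarly, every $H(p)$ differs in at most $\varepsilon\omega$ points from a test half-disk.

Two points of the same cell belong to the same *atom* if they lie in the same test sets, lie in the same stripes $S_{d,j}$, and have the same $R(p)$. A cell contains $O_m(1)$ atoms, each with at most $4\omega$ points.

*Parts.* Apply Theorem 8 to the windows of all stripes $S_{d,j}$ and to the atoms, the latter with empty matchings. We split $P$ into $m^2$ parts $P_{d,i}$ with $0\le d,i<m$. The sets $Q_{d,j}=P_{d,\,j\bmod m}\cap S_{d,j}$ partition $P$.

Let $s$ be the smallest prime that is at least the clique bound of Corollary 9 for these sets. Then

$$\omega/m^2\ \le\ s\ \le\ (1+5/m)\,\omega/m^2+o(\omega).$$

Let $T=\lceil m(1+g/h)\rceil$. We use $mT$ palettes, each a copy of $\mathbb Z_s$, and $Q_{d,j}$ uses palette $(d,\ j\bmod T)$. Together, the palettes have

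$$(1+g/h+O(1/m))\,\omega+o(\omega)\tag{3}$$

colors. Since $2g+h>1$, an edge between two different sets with the same palette joins some $Q_{d,j}$ and $Q_{d,j-T}$.

*Segments.* Discard the points of $Q_{d,j}$ with $\lfloor x_d\rfloor\equiv j\pmod m$. What remains of $Q_{d,j}$ falls into *segments* of width less than $m$, with no edges between them.

Let $X$ be a test half-disk. For each $d$, the value $\lfloor x_d\rfloor$ takes at most three values on $X$. Hence the points discarded from $X$ lie in at most $3m$ parts. Since $X$ is a union of $O_m(1)$ atoms, each part has $|X|/m^2+O_m(1)$ of its points. Thus $O(\omega/m)+o(\omega)$ points of $X$ are discarded here.

*Permutations.* We process the segments in order of increasing $j$. For a segment $Q\subseteq Q_{d,j}$, we compute a proper coloring by $\mathbb Z_s$ using Lemma 1, and we apply an affine bijection $\sigma$ of $\mathbb Z_s$ to the colors. We then discard every point of $Q$ that has a neighbor of the same color in $Q_{d,j-T}$. The points that are never discarded are properly colored.

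Suppose for the moment that $\sigma$ is uniformly random. A point $p\in Q$ is discarded with probability at most $|N(p)\cap Q_{d,j-T}|/s$. For a test half-disk $X$, the number of points discarded from $X\cap Q$ is a sum of $s$ terms, one for each original color $c$. The term of $c$ depends only on $\sigma(c)$, and it is at most $3$. For $c\ne c'$, the pair $(\sigma(c),\sigma(c'))$ is uniform among the pairs of distinct colors. Hence each covariance is $O(1/s)$, and the variance of the sum is $O(s)$.

The segment meets $O_m(1)$ test half-disks. By Chebyshev's inequality, for some $\sigma$ all these sums exceed their expectations by at most $O_m(\sqrt s)$. We find such a $\sigma$ by trying every affine bijection.

A test half-disk $X$ meets $O_m(1)$ segments. Therefore, this step discards at most $E/s+o(\omega)$ points of $X$, where

$$E=\sum_{d,j}\bigl|\{(p,p'):\ p\in X\cap Q_{d,j},\ \ p'\in N(p)\cap Q_{d,j-T}\}\bigr| .$$

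*Averaging.* Each point $p$ lies in a single set $Q_{d,j}$. Hence replacing $N(p)$ by $R(p)$ changes $E$ by at most $|X|\,\varepsilon\omega=O(\omega^2/m^3)$.

For fixed $d$ and $j$, the pairs with $p\in X\cap S_{d,j}$ and $p'\in R(p)\cap S_{d,j-T}$ form a disjoint union of $O_m(1)$ products of two atoms. Restricting $p$ and $p'$ to one part each multiplies their number by $m^{-4}$, up to an additive $O_m(\omega)$.

Let $\mu(p,p')$ be the number of indices $(d,j)$ with $p\in S_{d,j}$ and $p'\in S_{d,j-T}$. Since $\mu(p,p')\le m^2$, we may replace $R(p)$ by $N(p)$ again, and we obtain

$$E\ \le\ m^{-4}\sum_{p\in X}\ \sum_{p'\in N(p)}\mu(p,p')+O(\omega^2/m^3)+o(\omega^2).$$

An index counted by $\mu(p,p')$ satisfies $y_d(p')+g<jh/m\le y_d(p)$. For each $d$, at most $(m/h)\max\{0,\ y_d(p)-y_d(p')-g\}+1$ values of $j$ do so. The points $p$ and $p'$ are within distance $1$, and the $m$ directions are equally spaced. Hence $\mu(p,p')\le(\kappa+O(1/m))\,m^2$, where

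$$\kappa=\frac1{2\pi h}\int_{-\alpha}^{\alpha}(\cos\varphi-\cos\alpha)\,d\varphi=\frac{\sin\alpha-\alpha\cos\alpha}{\pi h}\le\frac{\alpha^3}{3\pi h}.$$

The double sum has at most $3\omega\cdot6\omega$ terms, and $s\ge\omega/m^2$. Therefore, $E/s\le(18\kappa+O(1/m))\,\omega+o(\omega)$.

*Sweep.* Every set $H(p)$ is within $\varepsilon\omega$ points of a test half-disk. It thus contains at most $(18\kappa+O(1/m))\,\omega+o(\omega)$ discarded points. We color the discarded points greedily in lexicographic order, with that many new colors plus one.

Adding these colors to (3), the coefficient of $\omega$ is at most

$$1+\frac{\cos\alpha+6\alpha^3/\pi}{h}+O(1/m)\ <\ 2.1489+O(1/m).$$

We fix $m$ so that it is less than $2.14895$. Then the $o(\omega)$ terms are at most $0.00005\,\omega+C$ for a constant $C$. Since $m$ is a constant, every step takes polynomial time. ∎

**Corollary 12.** *There is a deterministic polynomial-time $2.15$-approximation algorithm for coloring unit disk graphs.*

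*Proof.* If $\omega\ge1000\,C$, Theorem 11 uses at most $2.15\,\omega\le2.15\,\chi$ colors.

Otherwise, cut the plane into the strips $i\le y<i+1$. Every unit square contains $O(\omega)=O(1)$ points, so sorting a strip by $x$ gives a path decomposition of bounded width. We color each strip optimally by dynamic programming. There are no edges between two strips whose indices differ by at least $2$, so two palettes and $2\chi$ colors suffice. ∎

**Corollary 13.** *Every unit disk graph satisfies $\chi_f\le2.149\,\omega$.*

*Proof.* Replace each point by $k$ copies. The clique number becomes $k\omega$, and a coloring of the copies with $c$ colors shows that $\chi_f\le c/k$. Apply Theorem 11 and let $k\to\infty$. ∎

## 7 Conclusion

We lowered the factor for coloring unit disk graphs from $3$ to $2.149$ asymptotically, and to $2.15$ as an approximation factor. For the translates of a planar convex body, the asymptotic factor is at most $7/3$. Both results rest on the splitting theorem, which turns an average over shifts into a single coloring. The constants in Lemma 6 grow like a tower of exponentials, so the algorithm is not practical. It also needs the points, and not only the graph.

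**Open problem.** The best asymptotic ratio between $\chi$ and $\omega$ in unit disk graphs now lies between $3/2$ and $2.149$. We do not reach the value $3/2$ conjectured in [GM01], even for $\chi_f$. Is the ratio less than $2$?

It is also open whether the splitting theorem holds in $\mathbb R^3$. Lemma 4 uses that a chord has a single normal direction, which is true only in the plane.
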